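\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thmIntro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{Computable functions as three-body motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that escape is undecidable in the Newtonian three-body problem. There are three positive computable masses for which every computable function is realized by rational initial conditions: the motion spells out the result and ejects one body if the computation halts, and it stays bounded otherwise.
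\end{abstract}

\maketitle

\section{Introduction}

Many classes of dynamical systems are now known to contain members that compute. Since the work of Moore~\cite{Moore}, examples have been found among potential wells~\cite{Tao}, steady Euler flows~\cite{CMPP,CMP} and planar billiards~\cite{MR}. Recently, Cieliebak, Gonz\'alez-Prieto and Miranda~\cite{CGM} obtained every computable function as a return map of a Reeb flow on any coorientable contact $3$-manifold. In each case the system is taken from an infinite dimensional space and is shaped around the computation.

A partial function $f:\N\dashrightarrow\N$ is \emph{computable} if some Turing machine outputs $f(n)$ on each input $n$ in the domain of $f$ and runs forever on all other inputs. A real number is computable if an algorithm approximates it to any requested precision. The domain of a computable function can be undecidable. So if a flow realizes all computable functions, then no algorithm predicts the fate of its orbits, even from exact initial data.

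The oldest prediction problem in dynamics leaves almost no room for design. The equations of the \emph{three-body problem},
\begin{equation}\label{eq:newton}
 \ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_1,q_2,q_3\in\R^3,
\end{equation}
contain only the three masses. Kreisel~\cite{Kreisel} pointed to them as a possible source of noncomputable behaviour, and Wolfram~\cite[p.~1138]{Wolfram} conjectured that, with appropriate definitions, it is undecidable whether a body eventually escapes. Miranda and Ramos~\cite{MR} raise the same possibility for stability and ejection in celestial mechanics.

We will use solutions with $m_1=m_2$ that form an isosceles triangle at all times. A point $p=(r,\dot r,z,\dot z)\in\R^4$ with $r>0$ stands for the initial condition
\begin{equation}\label{eq:data}
 q_1=-q_2=(r,0,0),\quad q_3=(0,0,z),\qquad
 \dot q_1=-\dot q_2=(\dot r,1/r,0),\quad \dot q_3=(0,0,\dot z),
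\end{equation}
which is rational if $p$ is. The first two bodies form a binary revolving around the vertical axis at distance $r(t)$, and the third moves on the axis at height $z(t)$ above the binary. The solution is \emph{bounded} if the mutual distances are bounded for $t\geq0$. It \emph{escapes} if $r$ stays bounded and $\dot z$ has a positive limit as $t\to\infty$. At each local minimum of $z$ with $t>0$ we record the letter $1$ if the binary is expanding ($\dot r>0$) and $0$ otherwise. This gives a finite or infinite \emph{word}.

Our main result reads as follows.

\begin{thmIntro}\label{thm:main}
There exist computable masses $m_1=m_2>0$ and $m_3>0$ with the following property. For every computable function $f:\N\dashrightarrow\N$ there is a computable sequence $p_n\in\Q^4$ such that the solution of~\eqref{eq:newton} starting at $p_n$ exists for all $t\geq0$, has mutual distances bounded away from zero, and satisfies:
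\begin{itemize}
\item[(i)] if $f(n)$ is undefined, then the solution is bounded;
\item[(ii)] if $f(n)$ is defined, then the solution escapes, and its word is the binary expansion of $f(n)$ preceded by finitely many zeros.
\end{itemize}
\end{thmIntro}

In particular, for these fixed masses no algorithm decides from rational positions and velocities whether the system stays bounded or a body escapes (Corollary~\ref{cor:escape}). As far as we know, this is the first undecidability theorem for Newtonian gravity with fixed masses and finitely described initial data.

The proof has a dynamical and a computational part. The dynamical part takes place near the lowest energy at which the third body can escape. We construct coordinates in which a distant excursion of the third body is exactly a twist map, and we find mass ratios for which an orbit arrives from infinity and returns there with a circular binary at both ends. At distance $\delta$ from this orbit, each return stretches the phase of the binary by a factor of order $\delta^{-3}$. However, the outcome of the next return is determined by the phase up to an accuracy that is \emph{independent of $\delta$}.

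The computational part uses this gap to steer infinitely many orbits with one number, the overall scale $\mu$ of the masses. Each return of an orbit is decided by a block of digits of $\mu$ of fixed length, and the blocks that an orbit reads can be kept in an arithmetic progression whose step is proportional to $\log(1/\delta)$. We place the $n$-th orbit at distance about $\delta_0^{3^n}$ and make it read the blocks numbered $3^n(3k+2)$, $k\geq1$. These progressions are disjoint, so the words of all the orbits can be prescribed independently (Theorem~\ref{thm:words}).

Symbolic dynamics for isosceles motions goes back to Sitnikov, Alekseev and Moser~\cite{Sitnikov,Alekseev,Moser}. It realizes a given itinerary by a \emph{real} initial condition whose digits contain that itinerary, and it gives no information about rational points. The lower bounds and noncomputability arguments of Vasiliev--Pavlov~\cite{VP} and Smith~\cite{Smith} also concern real data, for which even equality is undecidable. The idea of producing undecidable behaviour by tuning a computable parameter is due to Braverman and Yampolsky~\cite{BY}. The closest result of this kind is that of Rojas and Yampolsky~\cite{RY}, who encode the halting problem in the patterns occurring along the critical orbit of a logistic map. There the parameter controls a single orbit. Here we ask the same question about infinitely many orbits, and the difficulty is to control all of them at once.

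The scope of Theorem~\ref{thm:main} should be stated clearly. The masses are specially tuned: the algorithm that produces their digits runs Turing machines for longer and longer times, and the flow distributes this information among the orbits. We do not construct a step-by-step conjugacy with a Turing machine in the sense of~\cite{MR}, and we do not know whether the theorem holds for rational masses. On the other hand, the masses are computable, so they are no oracle for the halting problem, and each $p_n$ is a finite object that is fixed before the corresponding computation is started.

\section{Computable functions and computable reals}

We first collect the notions from computability that will be used; see~\cite{PR,Weihrauch} for background.

\subsection{Sequences of words}
A \emph{word} is a nonempty finite or infinite sequence of letters $0$ and $1$, and $|W|\in\{1,2,\dots,\infty\}$ denotes its length. A sequence of words $(W_n)_{n\geq0}$ is \emph{computable} if an algorithm, given $(n,k)$, returns the $k$-th letter of $W_n$ or reports that $k>|W_n|$. It need not be decidable whether $W_n$ is finite.

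\begin{ex}\label{ex:universal}
Enumerate the Turing machines, let $f_e$ be the partial function computed by the $e$-th one, and fix a computable bijection $\langle\cdot,\cdot\rangle:\N^2\to\N$. If the $e$-th machine halts on input $n$ after $t$ steps, let $W_{\langle e,n\rangle}$ consist of $t$ zeros followed by the binary expansion of $f_e(n)$. Otherwise let it consist of infinitely many zeros. This sequence is computable, because the query about the $k$-th letter is answered by running the machine for $k$ steps.
\end{ex}

\subsection{Computable maps}\label{ss:comp}
A map on a compact box with rational vertices is \emph{computable} if an algorithm approximates it uniformly, to any requested precision, by polynomials with rational coefficients. We call it \emph{$C^k$-computable} if its derivatives up to order $k$ are computable as well. For maps on open sets these notions are understood locally. Intervals with rational endpoints are called rational. We use the following standard facts.
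\begin{itemize}
\item[(C1)] For $k\geq1$, $C^k$-computability is preserved by arithmetic operations, composition, integration, local inversion, and passage from a vector field with parameters to its flow for bounded time. Hence it passes to Poincar\'e maps between transverse sections. All derivatives of a computable analytic map are computable.
\item[(C2)] There is an algorithm that takes a computable function on a compact rational interval and halts if and only if the function is strictly positive.
\item[(C3)] A computable function on an interval that takes both signs has a computable zero.
\end{itemize}
Our algorithms will contain finitely many rational constants, of which we only need to know that they exist.

\section{Isosceles motions and twist maps}

\subsection{The isosceles problem}
We parametrize the masses by $\mu>0$ and $0<\nu<1/4$ as
\begin{equation}\label{eq:masses}
 m_1=m_2=4\mu,\qquad m_3=\mu\nu^2M,\qquad\text{where}\quad M=\frac{8}{1-\nu^2}.
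\end{equation}
The total mass is $\mu M$. With $R=\sqrt{r^2+z^2}$, the solution with initial condition~\eqref{eq:data} satisfies
\begin{equation}\label{eq:iso}
 \ddot r=\frac1{r^3}-\frac{\mu}{r^2}-\frac{\mu\nu^2Mr}{R^3},\qquad
 \ddot z=-\frac{\mu Mz}{R^3}.
\end{equation}
Up to a rescaling of time by $\mu^2$, the map
$$
 S_\mu(r,\dot r,z,\dot z)=(\mu r,\dot r/\mu,\mu z,\dot z/\mu)
$$
sends solutions with parameter $\mu$ to solutions with parameter $1$. It preserves words, boundedness and escape. We therefore work with $\mu=1$, and later let $\mu$ act on the initial conditions through $S_\mu$.

Put $r=1+\nu u$, $v=\dot u$ and $y=\dot z$. Then~\eqref{eq:iso} is the Hamiltonian system of
$$
 H=B+\frac{y^2}{2}-\frac MR,\qquad B=\frac{v^2}{2}+\frac{u^2}{2r^2},
$$
with conjugate pairs $(u,v)$ and $(z,y)$. This system is analytic in $\nu$ at $\nu=0$, where it splits into a harmonic oscillator and the equation $\ddot z=-8z(1+z^2)^{-3/2}$. It has the symmetry $\iota$ and the time reversal $\sigma$ given by
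$$
 \iota(u,v,z,y)=(u,v,-z,-y),\qquad \sigma(u,v,z,y)=(u,-v,z,-y).
$$
We will stay close to the level $H=0$, the lowest one on which the third body can reach infinity. For the Reeb dynamics below this level and the twist near infinity above it, see~\cite{HLOSY,HLOQS}.

The term $B$ is a radial Kepler Hamiltonian, and we describe it by the classical Poincar\'e variable
$$
 \xi=\frac L\nu\sqrt{\frac{2}{L+1}}\Bigl(\frac r{L^2}-1-\frac{ir\dot r}{L}\Bigr)e^{-ir\dot r/L},
 \qquad L=(1-2\nu^2B)^{-1/2}.
$$
Its argument $\theta$ is the mean anomaly measured from the apocenter, and $I:=|\xi|^2/2=(L-1)/\nu^2$ is the conjugate action. Thus $(u,v)\mapsto\xi$ preserves area. The formula shows that it is analytic in $(u,v,\nu)$ near the origin, equals $u-iv$ for $\nu=0$, and turns $\sigma$ into complex conjugation. We have
$$
 B=b(I):=\frac{1-(1+\nu^2I)^{-2}}{2\nu^2}=I+O(I^2).
$$
We write $X_F$ for the Hamiltonian vector field of a function $F$ in the $\xi$-plane, so that $X_I=\p_\theta$.

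\subsection{Averaging near infinity}
For $z>0$ the quantity $\tau:=-y$ increases along solutions, and we use it as time. On the level $H=h$ we have
$$
 \frac MR=D:=\frac{\tau^2}{2}+b(I)-h,\qquad z=\sqrt{M^2/D^2-r^2}.
$$
So the part $\{D>0\}$ of a neighbourhood of the origin in $(\tau,\xi,h,\nu)$-space parametrizes the states with large $z$ and small $u,v,y$. Since $\dot\tau=\p_zH$, implicit differentiation gives $d\xi/d\tau=X_F$ with $F=-z(\tau,\xi,h,\nu)$. Let $\cO$ be the ring of real analytic germs at the origin in $(\tau,\xi,h,\nu)$. Expanding the square root, we get
\begin{equation}\label{eq:F}
 F\in-M/D+D\,\cO .
\end{equation}
The function $F$ is even under $\sigma(\tau,\xi)=(-\tau,\bar\xi)$. The next lemma is an instance of the usual averaging method.

\begin{lem}\label{lem:average}
For each $k\geq1$ there is a computable analytic area preserving change of the variable $\xi$, depending on $(\tau,h,\nu)$, after which the Hamiltonian reads
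\begin{equation}\label{eq:nf}
 F=-M/D+DP_0+D^kP,\qquad P_0,P\in\cO,
\end{equation}
where $P_0$ and $P$ are computable, $P_0$ is independent of $\theta$, and $P$ has zero mean in $\theta$. The change commutes with $\sigma$, differs from the identity by $O(D^2)$, and multiplies $D$ by a positive unit of $\cO$. For $\nu=0$ it is the identity and $P=0$.
\end{lem}

\begin{proof}
We argue by induction, keeping $P_0$ and $P$ even under $\sigma$. The mean of $D^kP$ can always be moved into $DP_0$, so the case $k=1$ is~\eqref{eq:F}. Given~\eqref{eq:nf}, let $Q\in\cO$ be the solution with zero mean of $Mb'(I)\p_\theta Q=P$, namely
$$
 Q(\xi)=\frac{1}{2\pi Mb'(I)}\int_0^{2\pi}s\,P(e^{is}\xi)\,ds,
$$
and set $\chi=D^{k+2}Q$. The field $X_\chi$ is divisible by $D^{k+1}$, and $X_\chi D=-b'D^{k+2}\p_\theta Q$. Hence $X_\chi$ maps $D^j\cO$ to $D^{j+k+1}\cO$ for all $j\in\Z$, and its flow $\Psi^s$ (with $\tau,h,\nu$ frozen) multiplies $D$ by a positive unit. Moreover,
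$$
 X_\chi F\in-D^kP+D^{k+2}\cO,\qquad X_\chi^2F\in D^{2k+1}\cO,\qquad \p_\tau\chi\in D^{k+1}\cO .
$$
The substitution $\Psi^1$ transforms $F$ into
$$
 F\circ\Psi^1-\int_0^1\p_\tau\chi\circ\Psi^s\,ds
 =F+X_\chi F+\int_0^1\bigl((1-s)X_\chi^2F-\p_\tau\chi\bigr)\circ\Psi^s\,ds,
$$
which lies in $-M/D+DP_0+D^{k+1}\cO$. The function $\chi$ is odd under $\sigma$ and conjugation reverses the area form, so $\Psi^s$ commutes with $\sigma$ and the new Hamiltonian is even. For $\nu=0$ the original $F$ does not depend on $\theta$, so $P=\chi=0$ at each step. Finally, the powers of $D$ factor out explicitly in all these formulas, and computability follows from (C1).
\end{proof}

\subsection{Excursions as twist maps}
Orbits near infinity are usually studied through McGehee's invariant manifolds~\cite{McGehee,Moser,GMP}. We need a description that remains valid when the binary is circular, and the next lemma gives an exact one.

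\begin{lem}\label{lem:twist}
There are a rational $Y>0$ and, for small $\nu\geq0$, local sections $\Sigma^+\subset\{z>0,\ y=Y\}$ and $\Sigma^-=\sigma\Sigma^+$ with coordinates $(\zeta,h)$ ranging over a fixed neighbourhood of $0\in\CC\times\R$. Here $h=H$, and on each energy level $\zeta$ is an area preserving function of $(u,v)$, equal to $u-iv$ for $\nu=0$. The coordinates are $C^4$-computable jointly with $\nu$, and $\sigma(\zeta,h)=(\bar\zeta,h)$. For the orbit starting at $(\zeta,h)\in\Sigma^+$, put
$$
 I=|\zeta|^2/2,\qquad w=b(I)-h .
$$
\begin{enumerate}
\item[(a)] If $w\leq0$, then $z$ increases to infinity and $\dot z\to\sqrt{-2w}$.
\item[(b)] If $w>0$, then $z$ rises to a maximum of size $O(1/w)$, and then falls until the orbit meets $\Sigma^-$ at the point $\cT(\zeta,h):=(e^{i\Theta}\zeta,h)$, where
\begin{equation}\label{eq:Theta}
 \Theta=a\,b'(I)\,w^{-3/2}+\Theta_1(I,h,\nu),\qquad a=\pi M/\sqrt2,
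\end{equation}
and $\Theta_1$ is computable and analytic near the origin. At the maximum we have $v=0$ if and only if $e^{i\Theta/2}\zeta\in\R$.
\item[(c)] If $\zeta=0$ and $h=0$, then $z(t)\geq C^{-1}(1+t)^{2/3}$ and $|u|+|v|\leq Cz^{-2}$ for $t\geq0$, with $C$ independent of $\nu$.
\end{enumerate}
Along all these arcs, $|u|<1$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:average} with $k=16$, and keep the notation $\xi,I,D$ for the new variable. Then $M/R$ is comparable to $D$. Fix a small rational $Y>0$ such that the conclusions of that lemma hold for $|\tau|\leq Y$, and take $(\xi,h,\nu)$ in a much smaller neighbourhood of the origin, so that $D>0$ at $\tau=-Y$. Let $\Sigma^+$ be the section $\tau=-Y$.

For $-Y\leq\tau\leq0$ and $D>0$, the flow of $-M/D+DP_0$ from time $-Y$ to time $\tau$ is the rotation by
$$
 \vartheta(\tau,I,h,\nu)=\int_{-Y}^\tau\Bigl(\frac{Mb'(I)}{D^2}+\p_I(DP_0)\Bigr)d\tau' .
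$$
On the interval of integration, $D$ is smallest at $\tau'=\tau$. So the derivatives of $\vartheta$ of order $j$ are $O(D^{-2-j})$. The substitution $\xi=e^{i\vartheta}\tilde\xi$ leaves $I$ and $D$ unchanged and transforms the Hamiltonian into
$$
 \tilde F=D^{16}P(\tau,e^{i\vartheta}\tilde\xi,h,\nu),
$$
whose derivatives of order $j$ are $O(D^{16-3j})$. We extend $\tilde F$ by zero to $\{D\leq0\}$. By these bounds the extension is of class $C^5$. It is also $C^5$-computable, since we can use the bounds where $D$ is small and the formula elsewhere. It vanishes for $\nu=0$. Therefore its flow $\tilde\xi(-Y)\mapsto\tilde\xi(0)$ is a $C^4$-computable family of area preserving local diffeomorphisms, equal to the identity for $\nu=0$. We define the coordinate on $\Sigma^+$ by
$$
 \zeta:=\tilde\xi(0),
$$
restrict it to a small disk centered at $0$, and define the coordinate on $\Sigma^-$ by $\sigma(\zeta,h)=(\bar\zeta,h)$. Note that $w$ is the value of $D$ at $\tau=0$ along the extended flow.

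Suppose that $D$ vanishes along the solution, for the first time at $\tau_0\leq0$. For fixed $\tilde\xi$ the function $D$ decreases on $[\tau_0,0]$, so by uniqueness the solution is constant there, and $w=-\tau_0^2/2\leq0$. As $\tau\uparrow\tau_0$, the true orbit has $z\to\infty$ and $\dot z=-\tau\downarrow\sqrt{-2w}$. If instead $D$ never vanishes, then $w>0$. This proves (a).

For $w>0$ the true orbit thus reaches $\tau=0$, where $z=O(1/w)$ is maximal and $\xi=e^{i\Theta/2}\zeta$ with $\Theta:=2\vartheta(0,I,h,\nu)$. We have $v=0$ exactly when this point is fixed by $\sigma$, that is, when $\xi$ is real. The point $\bar\xi$ at $\tau=0$ lies on the orbit starting on $\Sigma^+$ with coordinate $e^{-i\Theta/2}\bar\xi$. Reversing that arc, we see that our orbit arrives on $\Sigma^-$ with coordinate $e^{i\Theta/2}\xi=e^{i\Theta}\zeta$. Formula~\eqref{eq:Theta} follows from
$$
 2\int_{-Y}^0\frac{d\tau}{(\tau^2/2+w)^2}=\frac{\pi}{\sqrt2}\,w^{-3/2}-2\int_Y^\infty\frac{d\tau}{(\tau^2/2+w)^2},
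$$
since the last integral is analytic for $|w|<Y^2/2$. This proves (b).

In case (c) we have $\tilde\xi(0)=0$, so $\tilde\xi=O(|\tau|)$ and $D$ is comparable to $\tau^2$. Now $X_{\tilde F}=O(D^{13})$ improves the bound to $\tilde\xi=O(|\tau|^{27})$. Undoing the change of variables, we get $|u|+|v|=O(D^2)=O(z^{-2})$. Finally, $\dot z=|\tau|$ is comparable to $z^{-1/2}$, which gives the lower bound for $z(t)$.
\end{proof}

By symmetry, the same map $\cT$ describes the excursions with $z<0$, from $\iota\Sigma^+$ to $\iota\Sigma^-$.

\subsection{A homoclinic orbit}
For $\nu=0$ consider the solution with $u=v=0$ and $z=z_0(t)$, where
$$
 \dot z_0=-4(1+z_0^2)^{-1/4},\qquad z_0(0)=0 .
$$
It has $H=0$, and it crosses first $\Sigma^-$ and then $\iota\Sigma^+$ transversally, both at $\zeta=0$. So for $(\zeta,h,\nu)$ near the origin there is a Poincar\'e map $g_\nu:\Sigma^-\to\iota\Sigma^+$. It is $C^4$-computable jointly with $\nu$ and preserves $h$ and the area in $\zeta$. Along the corresponding arcs $z$ is strictly monotone and $|u|<1$. The same map describes the upward passage from $\iota\Sigma^-$ to $\Sigma^+$. A downward passage, followed by a lower excursion and an upward passage, is thus given by the partially defined map
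$$
 \cG:=g_\nu\circ\cT\circ g_\nu:\Sigma^-\dashrightarrow\Sigma^+ .
$$
Along such an arc $z$ has exactly one local minimum. We denote by $V(\zeta,h)$ the value of $\dot r$ there.

\begin{lem}\label{lem:homoclinic}
There are arbitrarily small computable $\nu>0$ for which $\cG$ and $V$ are defined and $C^4$-computable near the origin and satisfy:
\begin{enumerate}
\item[(a)] $\cG(0,0)=(0,0)$ and $V(0,0)=0$;
\item[(b)] the derivative $A$ of $\zeta\mapsto\cG(\zeta,0)$ at $0$ has determinant $1$ and norm $\lambda\geq2$;
\item[(c)] the derivative $\Lambda$ of $\zeta\mapsto V(\zeta,0)$ at $0$ is nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g_\nu(0,0)=(\zeta_\nu,0)$, so that $\zeta_\nu$ is $C^1$ in $\nu$ and $\zeta_0=0$. We first claim that $\zeta_\nu\neq0$ for all small $\nu>0$. Otherwise there is a sequence $\nu\downarrow0$ for which both ends of the orbit through $(0,0)\in\Sigma^-$ obey the estimates of Lemma~\ref{lem:twist}(c), with $|z|$ and $|t|$ in place of $z$ and $t$. Normalize time by $z(0)=0$. The equation for $u$ is
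$$
 \ddot u+u=\nu\Bigl(\frac{u^2(1+r+r^2)}{r^3}-\frac{Mr}{R^3}\Bigr).
$$
Multiply by $\cos t$ and integrate over $\R$. The left side gives zero, because $u,\dot u\to0$ at both ends. The bracket is $O((1+|t|)^{-2})$ uniformly in $\nu$, and it converges pointwise to $-8(1+z_0^2)^{-3/2}$. By dominated convergence,
$$
 0=2\int_\R\frac{\cos t\,dt}{(1+z_0(t)^2)^{3/2}}=\int_0^\infty\frac{\cos t(z)\,dz}{(1+z^2)^{5/4}},
 \qquad t(z)=\frac14\int_0^z(1+s^2)^{1/4}ds .
$$
But $t(1)<\pi/3$ and $t(3)\leq\frac34 10^{1/4}<\pi/2$, so the integral over $z$ is at least
$$
 \tfrac12\,2^{-5/4}-\int_3^\infty z^{-5/2}dz>0.21-0.13>0 .
$$
This contradiction proves the claim.

(a) For small $\nu>0$ the point $(\zeta_\nu,0)$ thus has $w>0$, so $\cG$ is defined near the origin. By~\eqref{eq:Theta}, the angle $\Theta_\nu$ at this point is comparable to $|\zeta_\nu|^{-3}$. Fix a small $\nu_1>0$. For $0<\rho<|\zeta_{\nu_1}|$ let $\nu(\rho)$ be the largest $\nu<\nu_1$ with $|\zeta_\nu|=\rho$. On $[\nu(\rho),\nu_1]$ we have $|\zeta_\nu|\geq\rho$, so $\arg\zeta_\nu$ varies by $O(\rho^{-1})$, whereas $\Theta_{\nu(\rho)}$ is of order $\rho^{-3}$. Letting $\rho\to0$, we see that a continuous argument of $e^{i\Theta_\nu/2}\zeta_\nu$ is unbounded on $(0,\nu_1)$. By (C3), this number is real for some computable $\nu\in(0,\nu_1)$.

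For this $\nu$, Lemma~\ref{lem:twist}(b) shows that the orbit through $(0,0)\in\Sigma^-$ has $v=y=0$ at the minimum of $z$. Hence $V(0,0)=0$ and the orbit is symmetric under $\sigma$. It therefore arrives at $\sigma(0,0)=(0,0)\in\Sigma^+$. Computability of $\cG$ and $V$ follows from (C1).

(b) All three factors of $\cG$ preserve area. The derivatives of $g_\nu$ and of its inverse are bounded uniformly in $\nu$. In polar frames, the derivative of $\cT(\cdot,0)$ at $\zeta_\nu$ is a shear with coefficient $2I\p_I\Theta$, whose absolute value is comparable to $|\zeta_\nu|^{-3}$. So $\lambda\geq2$ if $\nu_1$ is small enough.

(c) Near the minimum of $z$, the surface $\{y=0,\ H=0\}$ is a transverse section with coordinates $(r,\dot r)$. The Poincar\'e map to it from $\Sigma^-\cap\{H=0\}$ is a local diffeomorphism, and $V(\cdot,0)$ is one of its components.
\end{proof}

From now on we fix such a $\nu$ and denote by $\Gamma$ the orbit through $(0,0)\in\Sigma^-$. All constants may depend on $\nu$.

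\begin{rem}
Along $\Gamma$ the binary is asymptotically circular in both time directions; compare the question of Montgomery in~\cite[\S4]{Montgomery}. Near $\Gamma$, the return map $\cT\circ\cG$ is approximately a linear map followed by a singular twist. Maps of this form, with a logarithmic twist, are familiar from saddle-center loops~\cite{MHO}. It is essential below that our twist blows up like a power.
\end{rem}

\section{Regular curves and prescribed words}

\subsection{Regular curves}
As $\mu$ varies, the $k$-th intersection of the orbit of $S_\mu p$ with $\Sigma^-$ traces a curve. The following definition describes a curve that winds at nearly constant speed around a circle of radius of order $\delta$, making one turn while $\mu$ changes by an amount of order $\ell$. It involves a constant $\kappa$ that is fixed in Lemma~\ref{lem:step}.

\begin{defn}\label{def:regular}
Let $\delta,\ell>0$ and $\eps=\kappa\delta^2$. Write a $C^2$ curve $\gamma(\mu)=(\zeta,h)$ in $\Sigma^-$ with $\zeta\neq0$ as
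$$
 \zeta=\sqrt{2\eps x}\,e^{i\phi},\qquad h=\eps\eta .
$$
We call $\gamma$ \emph{$(\delta,\ell)$-regular} on a compact interval $J$ if at each point of $J$
\begin{gather*}
 1<x<3,\qquad 1<\ell|\phi'|<2,\\
 \max\bigl\{|\eta-1|,\ \ell|x'|,\ \ell|\eta'|,\ \ell^2|x''|,\ \ell^2|\eta''|,\ \ell^2|\phi''|\bigr\}<\delta .
\end{gather*}
\end{defn}

Regularity passes to subintervals. The next lemma is the main step of the construction. Two features matter: the constant $c$ does not depend on $\delta$, and the new scale is exactly $\delta^3\ell$, so that no error accumulates under iteration.

\begin{lem}\label{lem:step}
There are positive rationals $\kappa,c,\delta_*$ with the following property. Let $\delta\leq\delta_*$ and $\ell$ be positive rationals, let $\gamma$ be $(\delta,\ell)$-regular on an interval $J$ of length $9\ell$, and let a sign be given. Then $J$ contains compact rational intervals $J'$ and $J''$ of length $c\ell$ on which $V\circ\gamma$ is nonzero with the given sign, and such that:
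\begin{enumerate}
\item[(a)] on $J'$ we have $w\circ\cG\circ\gamma>c\eps$, and $\cT\circ\cG\circ\gamma$ is $(\delta,\delta^3\ell)$-regular;
\item[(b)] on $J''$ we have $w\circ\cG\circ\gamma<0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first choose the intervals in a linear model. For $x_0\in[1,3]$, $1\leq|\omega|\leq2$ and $\phi_0\in\R/2\pi\Z$, set
$$
 E(s)=e^{i(\phi_0+\omega s)},\qquad
 \hat x(s)=x_0|AE(s)|^2=x_0\bigl(\lambda^{-2}\cos^2\psi+\lambda^2\sin^2\psi\bigr),
$$
where $\psi=\psi(s)$ is the angle from the most contracted direction of $A$ to $E(s)$. The parameters range over a compact set, and all constants below are uniform in them. The minimum of $\hat x$ is at most $3/4$ and its maximum is at least $4$. So there are $c_1,C_1>0$ such that, wherever $7/8\leq\hat x\leq2$,
\begin{equation}\label{eq:away}
 \operatorname{dist}\bigl(\psi,\tfrac\pi2\Z\bigr)\geq c_1,\qquad c_1\leq|\hat x'|\leq C_1 .
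\end{equation}
Where $\hat x>1$, define
$$
 \Omega=\tfrac32\,a\,\kappa^{-3/2}(\hat x-1)^{-5/2}\,|\hat x'| .
$$
Fix an integer $\kappa$ so large that $\Omega<1$ whenever $\hat x=2$. Then fix $c_2\in(0,1)$ so small that $\Omega>2$ whenever $\hat x=1+c_2$. By the intermediate value theorem there is an angle $\psi_1$ at which $\Omega=3/2$ and $1+c_2\leq\hat x\leq2$. There is also an angle $\psi_2$ at which $\hat x=7/8$.

The values of $\hat x$ and $|\hat x'|$ are the same at the four angles $\pm\psi_j$, $\pi\pm\psi_j$, and all four occur for $s\in[1,8]$. By~\eqref{eq:away}, the corresponding unit vectors are the vertices of a rectangle that contains a fixed disk around $0$. Since $\Lambda\neq0$, at one of them $\Lambda E$ has the given sign and is bounded away from zero. Call the corresponding parameter $s_j\in[1,8]$, for $j=1,2$. By uniform continuity there is a rational $c\in(0,c_2/4)$ such that $\Lambda E$ keeps its sign and stays bounded away from zero on both intervals $[s_j,s_j+c]$, and
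\begin{equation}\label{eq:model}
\begin{aligned}
 &1+c_2/2\leq\hat x\leq5/2\quad\text{and}\quad 5/4\leq\Omega\leq7/4 &&\text{on }[s_1,s_1+c],\\
 &\hat x\leq15/16 &&\text{on }[s_2,s_2+c].
\end{aligned}
\end{equation}

Now parametrize $J$ by $\mu=\mu_0+\ell s$ with $s\in[0,9]$, and let $x_0,\phi_0,\omega$ be the values of $x,\phi,d\phi/ds$ at $s=0$. In the rest of the proof, $O_2(\delta)$ denotes a function of $s$ that is $O(\delta)$ together with its first two derivatives, with constants independent of $\gamma,\delta,\ell$. Regularity gives
$$
 \zeta/\sqrt{2\eps}=\sqrt{x_0}\,E+O_2(\delta),\qquad \eta=1+O_2(\delta).
$$
Write $\cG\circ\gamma=(\zeta_1,h)$ and $x_1=|\zeta_1|^2/(2\eps)$, and let $w$ stand for $w\circ\cG\circ\gamma$. Since $\zeta=O(\delta)$ and $h=O(\delta^2)$, Lemma~\ref{lem:homoclinic} and Taylor's formula yield
$$
 \zeta_1/\sqrt{2\eps}=\sqrt{x_0}\,AE+O_2(\delta),\qquad
 (V\circ\gamma)/\sqrt{2\eps}=\sqrt{x_0}\,\Lambda E+O_2(\delta),
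$$
and hence
$$
 x_1=\hat x+O_2(\delta),\qquad w/\eps=\hat x-1+O_2(\delta).
$$
For small $\delta$ this gives the sign of $V\circ\gamma$ on both intervals, the inequality $w<0$ on the second, and the inequalities $w>c\eps$ and $1<x_1<3$ on the first.

On the first interval the curve $\cT\circ\cG\circ\gamma$ has coordinates $x_1$, $\eta$ and $\phi_1=\arg\zeta_1+\Theta$. The first two $s$-derivatives of $x_1$ and $\arg\zeta_1$ are bounded, and~\eqref{eq:Theta} gives
$$
 \delta^3\Theta=a\kappa^{-3/2}(\hat x-1)^{-3/2}+O_2(\delta).
$$
With $\ell_1=\delta^3\ell$ and primes denoting derivatives in $\mu$, it follows that
$$
 \ell_1|\phi_1'|=\Omega+O(\delta),\qquad
 \ell_1^2|\phi_1''|+\ell_1|x_1'|+\ell_1^2|x_1''|=O(\delta^3).
$$
The conditions on $\eta$ are inherited from $\gamma$. By~\eqref{eq:model}, the new curve is $(\delta,\ell_1)$-regular if $\delta_*$ is small enough. Finally, all the required inequalities are strict and both intervals lie in the interior of $J$, so small translations make them rational.
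\end{proof}

\subsection{From rational initial conditions to regular curves}
We need a point of $\Gamma$ at which $S_\mu$ changes the energy. We have $\nu^2H=K-U+\frac12$ with
$$
 K=\tfrac12(\dot r^2+r^{-2}+\nu^2\dot z^2),\qquad U=1/r+\nu^2M/R,
$$
and $K\circ S_\mu=\mu^{-2}K$, $U\circ S_\mu=\mu^{-1}U$. By~\eqref{eq:iso}, the function $\alpha:=\frac{d}{d\mu}\big|_{\mu=1}H\circ S_\mu$ satisfies the Lagrange--Jacobi identity
$$
 \nu^2\alpha=U-2K=-\frac12\frac{d^2}{dt^2}(r^2+\nu^2z^2).
$$
Along $\Gamma$, the function $r^2+\nu^2z^2$ is analytic and tends to $+\infty$ in both time directions. So it is not affine, and the zeros of $\alpha$ on $\Gamma$ are isolated.

Fix a point $p_*\in\Gamma$ with $\alpha(p_*)\neq0$, just before $\Gamma$ meets $\Sigma^+$. Following the flow to $\Sigma^+$ defines a $C^4$-computable submersion $\Pi$ from a small rational box around $p_*$ to $\Sigma^+$, with $\Pi(p_*)=(0,0)$. Along the arcs involved, $z>0$ and $|u|<1$. For a point $p$ we consider the curve
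$$
 \gamma_p(\mu):=\cT\circ\Pi(S_\mu p),
$$
which is defined when $S_\mu p$ lies in the interior of the box and $w\circ\Pi(S_\mu p)>0$.

\begin{lem}\label{lem:insert}
After decreasing $\delta_*$, there is a rational $\ell_0>0$ with the following property. For every $\delta\leq\delta_*$ and every compact interval $J\subset[1,5/4]$ of length $9\ell_0\delta^5$, there is $p\in\Q^4$ such that $\gamma_p$ is defined and $(\delta,\ell_0\delta^5)$-regular on $J$.
\end{lem}

\begin{proof}
Choose $\ell_0$ such that $\beta:=\frac32a\kappa^{-5/2}|\alpha(p_*)|\ell_0$ lies in $(3/2,7/4)$, and put $\ell=\ell_0\delta^5$. Since $\Pi$ is a submersion, there is a point $p_1$ within $O(\delta)$ of $p_*$ whose image has $I=2\eps$ and $h=\eps$. Pick $\mu_0\in J$, let $p=S_{\mu_0}^{-1}p_1$, and write $\Pi(S_\mu p)=(\zeta,h)$.

The first two derivatives of $\zeta$ and $h$ in $\mu$ are bounded, and $|J|=O(\delta^5)$. So on $J$ we have
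$$
 I'=O(\delta),\quad I''=O(1),\quad x=2+O(\delta^4),\quad \eta=1+O(\delta^3),\quad w=\eps\bigl(1+O(\delta^2)\bigr).
$$
The group law $S_\mu S_{\tilde\mu}=S_{\mu\tilde\mu}$ gives $h'=\alpha(S_\mu p)/\mu$, hence $w'=-\alpha(p_*)/\mu+O(\delta)$. The phase of $\gamma_p$ is $\phi=\arg\zeta+\Theta$. The $j$-th derivative of $\arg\zeta$ is $O(\delta^{-j})$ for $j=1,2$, and~\eqref{eq:Theta} gives
$$
 \Theta'=\tfrac32a\,\eps^{-5/2}\bigl(\alpha(p_*)/\mu+O(\delta)\bigr),\qquad \Theta''=O(\delta^{-7}).
$$
Thus $\ell|\phi'|=\beta/\mu+O(\delta)$ with $6/5<\beta/\mu<7/4$, and all six terms of the maximum in Definition~\ref{def:regular} are $O(\delta^3)$. So $\gamma_p$ is regular for small $\delta$. This is an open condition on $p$, and we may replace $p$ by a nearby rational point.
\end{proof}

\subsection{Steering infinitely many orbits with one mass}
We can now prescribe the words of a whole sequence of rational initial conditions.

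\begin{thm}\label{thm:words}
Let $\nu$ be as in Lemma~\ref{lem:homoclinic}, and let $(W_n)_{n\geq0}$ be any sequence of words. Then there are $\mu\in[1,5/4]$ and points $p_n\in\Q^4$ such that, for the masses~\eqref{eq:masses}, the solution starting at $p_n$ exists for all $t\geq0$, has mutual distances bounded away from zero, and has the word $W_n$. It escapes if $W_n$ is finite and is bounded if $W_n$ is infinite.

The point $p_n$ depends only on $W_0,\dots,W_{n-1}$. If the sequence $(W_n)$ is computable, then so are $\mu$ and the sequence $(p_n)$.
\end{thm}

\begin{proof}
Fix a positive rational $\delta_0\leq\min\{\delta_*,c/9\}$ with $9\ell_0\delta_0^5\leq1/4$. For $n\geq0$, $j\geq5$ and $k\geq1$ set
$$
 \delta_n=\delta_0^{3^n},\qquad \ell_j=\ell_0\delta_0^{\,j},\qquad j(n,k)=3^n(3k+2).
$$
The map $(n,k)\mapsto j(n,k)$ is injective because $3\nmid3k+2$, and
\begin{equation}\label{eq:scales}
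 \ell_{j(n,1)}=\ell_0\delta_n^5,\qquad \ell_{j(n,k+1)}=\delta_n^3\,\ell_{j(n,k)} .
\end{equation}
We construct compact rational intervals $J_5\supset J_6\supset\cdots$ with $|J_j|=9\ell_j$, starting from $J_5=[1,1+9\ell_5]$. At the same time we choose the points $p_n$, in such a way that the curves
$$
 \gamma_{n,1}=\gamma_{p_n},\qquad \gamma_{n,k+1}=\cT\circ\cG\circ\gamma_{n,k}
$$
have the following property:
\begin{equation}\label{eq:induction}
 \gamma_{n,k}\text{ is defined and $(\delta_n,\ell_j)$-regular on $J_j$, for $j=j(n,k)$ and $k\leq|W_n|$.}
\end{equation}

Suppose that $J_j$ is given. If $j$ is not of the form $j(n,k)$ with $k\leq|W_n|$, let $J_{j+1}$ be the leftmost subinterval of $J_j$ of length $9\ell_{j+1}$. Now let $j=j(n,k)$ with $k\leq|W_n|$. If $k=1$, we first choose $p_n$ by Lemma~\ref{lem:insert}, which gives~\eqref{eq:induction} in view of~\eqref{eq:scales}. If $k>1$, then~\eqref{eq:induction} holds by induction. Apply Lemma~\ref{lem:step} to $\gamma_{n,k}$ on $J_j$, with the sign $+$ if the $k$-th letter of $W_n$ is $1$ and $-$ if it is $0$. Take the interval $J'$ if $k<|W_n|$ and the interval $J''$ if $k=|W_n|$. It has length $c\ell_j\geq9\ell_{j+1}$, and we let $J_{j+1}$ be its leftmost subinterval of length $9\ell_{j+1}$.

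If $k<|W_n|$, then by Lemma~\ref{lem:step}(a) and~\eqref{eq:scales} the curve $\gamma_{n,k+1}$ is $(\delta_n,\ell_{j(n,k+1)})$-regular on all of $J_{j+1}$. Hence~\eqref{eq:induction} holds for $(n,k+1)$, whatever choices are made for the other orbits in between. This completes the induction.

Let $\mu$ be the common point of the intervals $J_j$. The orbit of $S_\mu p_n$ meets $\Sigma^-$ successively at the points $\gamma_{n,k}(\mu)$, $k\leq|W_n|$. Each of them is followed by exactly one local minimum of $z$ before the orbit returns to $\Sigma^+$, and the sign of $\dot r$ there gives the $k$-th letter of $W_n$. On the remaining arcs $z>0$, so $\ddot z<0$ and there are no minima. Thus the word is $W_n$. On all arcs $|u|<1$, so $3/4<r<5/4$ and the solution exists for all $t\geq0$. If $W_n$ is finite, then the last arrival on $\Sigma^+$ has $w<0$, and the solution escapes by Lemma~\ref{lem:twist}(a). If $W_n$ is infinite, then the arcs from $\Sigma^-$ to $\Sigma^+$ stay near a compact part of $\Gamma$ and end with $w>c\kappa\delta_n^2$. So the solution is bounded by Lemma~\ref{lem:twist}(b). Applying $S_\mu^{-1}$ gives the same conclusions for $p_n$ and the masses~\eqref{eq:masses}.

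It remains to specify how the choices are made. The curves $\gamma_{n,k}$ are finite compositions of fixed $C^2$-computable maps, and the conclusions of Lemmas~\ref{lem:step} and~\ref{lem:insert} are finite lists of strict inequalities on compact rational intervals. So we run the test (C2) in parallel on all rational candidates for $J'$, $J''$ or $p_n$, and take the first candidate that is accepted. By the lemmas, each search terminates. The stages before $j(n,1)=5\cdot3^n$ consult only $W_0,\dots,W_{n-1}$, so $p_n$ depends only on these words. If $(W_n)$ is computable, the whole construction is an algorithm that outputs the points $p_n$ and the intervals $J_j$, and the latter determine $\mu$ to any precision.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:words} to the sequence of Example~\ref{ex:universal}. Since $\mu$ and $\nu$ are computable, so are the masses~\eqref{eq:masses}. For $f=f_e$, the points $p_{\langle e,n\rangle}$, $n\in\N$, have the required properties.
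\end{proof}

\subsection{Undecidable escape and unprovable stability}
We close with the consequences for prediction. Throughout, the masses are those constructed in the proof of Theorem~\ref{thm:main}. A set is \emph{recursively enumerable} if it is the domain of a computable function. Such a set is \emph{complete} if every recursively enumerable set is its preimage under a total computable map. Consider the open set
$$
 \cU=\{(r,\dot r,z,\dot z)\mid \dot z>0,\ z\dot z^2>22\}.
$$

\begin{cor}\label{cor:escape}
No algorithm decides, from rational initial positions and velocities, whether the solution of~\eqref{eq:newton} is bounded. This remains true under the promise that the solution is free of collisions and either is bounded or escapes. Moreover, the set of rational $p$ whose forward orbit meets $\cU$ is a complete recursively enumerable set.
\end{cor}

\begin{proof}
The first two assertions follow by applying Theorem~\ref{thm:main} to a computable function with undecidable domain. For the last one, note that the total mass $\mu M$ is less than $11$. By~\eqref{eq:iso}, the quantity $\dot z^2/2-11/z$ therefore increases while $z,\dot z>0$. It is positive on $\cU$, so an orbit that enters $\cU$ is unbounded. Conversely, an escaping orbit enters $\cU$. Hence, for each computable $f$, the orbit of $p_n$ meets $\cU$ if and only if $f(n)$ is defined, which gives the required reduction. Finally, conservation of energy keeps $r$ away from zero along every solution of~\eqref{eq:iso}. So these solutions are global and can be computed from $p$, and an entry into the open set $\cU$ is detected in finite time. Thus the set is recursively enumerable.
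\end{proof}

\begin{cor}\label{cor:unprovable}
\begin{enumerate}
\item[(a)] No total computable function of $p\in\Q^4$ bounds the number of local minima of $z$ on all escaping solutions with rational initial condition $p$.
\item[(b)] Consider a recursively axiomatized theory that expresses the statements ``the solution starting at $p$ is bounded'', for $p\in\Q^4$, and proves no false one. Then it fails to prove some true one.
\end{enumerate}
\end{cor}

\begin{proof}
Let $f=f_e$ have undecidable domain. By Example~\ref{ex:universal}, the word of $p_{\langle e,n\rangle}$ is longer than the running time of the machine on each input $n$ on which it halts. So a bound as in (a) would decide the domain of $f$. If the theory in (b) proved all the true statements, then listing its theorems would enumerate the complement of the domain of $f$, which would again make the domain decidable.
\end{proof}

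\begin{rem}
Given a machine, an input and a finite string, it is a recursively enumerable condition that the machine halts with this string on its tape. So Corollary~\ref{cor:escape} shows that the three-body flow is Turing complete in the sense of~\cite{CMPP,CMP}, with rational initial points and one fixed semialgebraic open set.

The special mass ratio enters only through Lemma~\ref{lem:homoclinic}, which supplies arbitrarily strong stretching with windows of a fixed relative size. In restricted three-body problems, Newhouse domains give hyperbolic sets of nearly full dimension for locally residual sets of parameters~\cite{GK,GMP}. We do not know whether such sets can replace the orbit $\Gamma$ and extend Theorem~\ref{thm:main} to an interval of mass ratios.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Alekseev} V.~M. Alekseev. Quasirandom dynamical systems I--III. \emph{Math. USSR Sb.} 5 (1968), 73--128; 6 (1968), 505--560; 7 (1969), 1--43.

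\bibitem{BY} M.~Braverman and M.~Yampolsky. \emph{Computability of Julia Sets}. Springer, 2009.

\bibitem{CMP} R.~Cardona, E.~Miranda, and D.~Peralta-Salas. Computability and Beltrami fields in Euclidean space. \emph{J. Math. Pures Appl.} 169 (2023), 50--81.

\bibitem{CMPP} R.~Cardona, E.~Miranda, D.~Peralta-Salas, and F.~Presas. Constructing Turing complete Euler flows in dimension 3. \emph{Proc. Natl. Acad. Sci. USA} 118 (2021), e2026818118.

\bibitem{CGM} K.~Cieliebak, \'A.~Gonz\'alez-Prieto, and E.~Miranda. Computable functions as Reeb flows. arXiv:2607.10022.

\bibitem{GMP} M.~Garrido, P.~Mart\'in, and J.~Paradela. Parabolic saddles and Newhouse domains in celestial mechanics. arXiv:2411.02761.

\bibitem{GK} A.~Gorodetski and V.~Kaloshin. On the Hausdorff dimension of oscillatory motions in three-body problems. arXiv:2610.25750.

\bibitem{HLOQS} X.~Hu, L.~Liu, Y.~Ou, Z.~Qiao, and P.~A.~S. Salom\~ao. ECH constraints and twist dynamics in the spatial isosceles three-body problem. arXiv:2602.24025.

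\bibitem{HLOSY} X.~Hu, L.~Liu, Y.~Ou, P.~A.~S. Salom\~ao, and G.~Yu. A symplectic dynamics approach to the spatial isosceles three-body problem. arXiv:2308.00338.

\bibitem{Kreisel} G.~Kreisel. A notion of mechanistic theory. \emph{Synthese} 29 (1974), 11--26.

\bibitem{McGehee} R.~McGehee. A stable manifold theorem for degenerate fixed points with applications to celestial mechanics. \emph{J. Differential Equations} 14 (1973), 70--88.

\bibitem{MHO} A.~Mielke, P.~Holmes, and O.~O'Reilly. Cascades of homoclinic orbits to, and chaos near, a Hamiltonian saddle-center. \emph{J. Dynam. Differential Equations} 4 (1992), 95--126.

\bibitem{MR} E.~Miranda and I.~Ramos. Two-dimensional billiards are Turing complete. arXiv:2512.19156.

\bibitem{Montgomery} R.~Montgomery. Halfway between heaven and hell. arXiv:2603.18434.

\bibitem{Moore} C.~Moore. Unpredictability and undecidability in dynamical systems. \emph{Phys. Rev. Lett.} 64 (1990), 2354--2357.

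\bibitem{Moser} J.~Moser. \emph{Stable and Random Motions in Dynamical Systems}. Princeton University Press, 1973.

\bibitem{PR} M.~B. Pour-El and J.~I. Richards. \emph{Computability in Analysis and Physics}. Springer, 1989.

\bibitem{RY} C.~Rojas and M.~Yampolsky. The computational capacity of the logistic family. arXiv:2611.03028.

\bibitem{Sitnikov} K.~Sitnikov. The existence of oscillatory motions in the three-body problem. \emph{Dokl. Akad. Nauk SSSR} 133 (1960), 303--306.

\bibitem{Smith} W.~D. Smith. Church's thesis meets the $N$-body problem. \emph{Appl. Math. Comput.} 178 (2006), 154--183.

\bibitem{Tao} T.~Tao. On the universality of potential well dynamics. \emph{Dyn. Partial Differ. Equ.} 14 (2017), 219--238.

\bibitem{VP} N.~N. Vasiliev and D.~A. Pavlov. The computational complexity of the initial value problem for the three body problem. arXiv:1704.08762.

\bibitem{Weihrauch} K.~Weihrauch. \emph{Computable Analysis}. Springer, 2000.

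\bibitem{Wolfram} S.~Wolfram. \emph{A New Kind of Science}. Wolfram Media, 2002.

\end{thebibliography}

\end{document}
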